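\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hm}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title{\bf On Stationary Solutions of the Polyharmonic Lane--Emden Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove partial regularity for stationary weak solutions, of any sign, of
\[
(-\Delta)^m u=|u|^{p-1}u\quad\hbox{in }\Omega\subset\R^n,
\]
for every order $m$, every dimension $n>2m$ and every supercritical $p$: the singular set has zero Hausdorff measure of dimension $n-2m\frac{p+1}{p-1}$. The proof does not need a monotone quantity. It also applies to nonlinearities without scaling symmetry, up to the Trudinger--Moser--Adams growth $e^{u^2}$. For these the singular set is $\Hm^{n-2m}$-null, and this can fail for the growth $e^{u^q}$ with any $q>2$. We also describe the weak limits of stationary solutions of the Lane--Emden and Liouville equations of every order.
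\end{abstract}

\section{Introduction and main results}

This paper is concerned with the regularity of weak solutions of the polyharmonic Lane--Emden equation
\begin{equation}\label{LE}
(-\Delta)^m u=|u|^{p-1}u\quad\hbox{in }\Omega\subset\R^n,\qquad p>\frac{n+2m}{n-2m},
\end{equation}
and, more generally, of
\begin{equation}\label{eq}
(-\Delta)^m u=f(u)\quad\hbox{in }\Omega .
\end{equation}
Throughout, $m\ge1$ is an integer, $n>2m$, and
\[
d:=n-2m,\qquad d_p:=n-2m\frac{p+1}{p-1}>0 .
\]

In the second order case, Pacard \cite{Pa} showed that positive stationary solutions of \eqref{LE} are regular outside a closed set of dimension at most $d_p$. As in the work of Evans \cite{Ev} on harmonic maps, the starting point is a monotonicity formula, which transfers smallness of the scaled energy from one ball to all smaller balls. Wang and Wei \cite{WW} analysed weak limits of such solutions, following Lin \cite{Li}.

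For the biharmonic equation, D\'avila, Dupaigne, Wang and Wei \cite{DDWW} found a monotonicity formula that holds for every supercritical $p$.

The situation changes at order six. Blatt \cite{Bl} proved a monotonicity formula and partial regularity for $m=3$ when $n\le20$ or $p<\frac{n+28}{n-20}$. In their classification of finite Morse index solutions, Luo, Wei and Zou \cite{LWZ1} obtained the formula when $n\le30$ or
\[
p<\frac{5n+30-\sqrt{15n^2-60n+190}}{5n-30-\sqrt{15n^2-60n+190}},
\]
and observed that Blatt's theorem extends to this range. Formulas for $m\ge4$, again with restrictions on the parameters, are given in \cite{LWZ2,LWZ3}. Some restriction is inherent in this approach; see Remark \ref{sign}.

Less is known for other nonlinearities, even when $m=1$. For the Liouville equation $-\Delta u=e^u$, partial regularity of stationary solutions is due to Da Lio \cite{DL} for $n=3$. Fu, Wang, Wang and Wu \cite{FWWW} recently proved that the singular set is $\Hm^{n-2}$-null in every dimension. For a general $f$ no suitable monotonicity formula is known; see Figalli and Franceschini \cite{FF}, who treat stable solutions.

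We remove all restrictions on $m$, $n$ and $p$ in \eqref{LE}, and treat powers, exponentials and intermediate growths by one argument. Let $f$ be continuous, with a primitive $F\ge0$.

\begin{definition}
A function $u\in W^{m,2}_{loc}(\Omega)$ with $f(u),F(u)\in L^1_{loc}(\Omega)$ is a \emph{stationary solution} of \eqref{eq} if it solves \eqref{eq} in distributions and
\[
\frac{d}{d\tau}\Big|_{\tau=0}\int\Big(\frac12|\nabla^m u_\tau|^2-F(u_\tau)\Big)=0,\qquad u_\tau(y):=u(y+\tau X(y)),
\]
for every $X\in C_c^\infty(\Omega,\R^n)$. The integral is over a relatively compact neighbourhood of the support of $X$. The \emph{singular set} $\Sing u$ is the complement of the largest open set in which $u$ is locally bounded.
\end{definition}

Outside $\Sing u$ the solution is classical if $f$ is locally H\"older continuous, and smooth if $f$ is smooth. Our first result is the following.

\begin{theorem}\label{T1}
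Let $m\ge1$, $n>2m$ and $p>\frac{n+2m}{n-2m}$. There are $\e_*,C>0$, depending only on $m,n,p$, such that for every stationary solution $u$ of \eqref{LE} and every ball $B_r(x)\Subset\Omega$,
\[
r^{-d_p}\int_{B_r(x)}|u|^{p+1}\le\e_*\quad\Longrightarrow\quad \sup_{B_{r/4}(x)}|u|\le Cr^{-\frac{2m}{p-1}}.
\]
Moreover, $\Hm^{d_p}(\Sing u)=0$.
\end{theorem}

\begin{remark}
Letting $r\to\infty$ gives a Liouville theorem: an entire stationary solution with $\liminf_{r\to\infty}r^{-d_p}\int_{B_r}|u|^{p+1}<\e_*$ vanishes. Every integer in $[0,d_p)$ is the dimension of the singular set of some stationary solution; see Section \ref{examples}.
\end{remark}

To describe the general nonlinearities, we use a function $U(\tau)$. It is the height at which $f$ becomes effective on balls of radius $e^{-\tau}$.

\begin{definition}\label{adm}
Let $U\in C^2([0,\infty))$ with $U,U'>0$, and put $k:=U'/U$. We call $f$ \emph{admissible with profile} $U$ if
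\begin{equation}\label{U}
k(0)<d/2,\qquad 0\le(1/k)'\le2,
\end{equation}
and there is $A\ge1$ such that, whenever $|s|=U(\tau)$,
\begin{equation}\label{F}
|f(s)|\le\frac{Ae^{2m\tau}|s|}{k(\tau)},\qquad
F(s)\le\Big(\frac{k(\tau)}{2m+2k(\tau)}+\frac A{1+\tau}\Big)\big(sf(s)+A\big).
\end{equation}
The associated gauge function is $h(r):=r^{d}\,(UU')(\log\frac1r)$, $0<r\le1$.
\end{definition}

The second condition in \eqref{U} says that $\log U$ is concave and $U^2$ is convex. Here are the main examples; $a$ is a large constant.
\begin{itemize}
\item[(a)] $f(s)=|s|^{p-1}s$, with $U=e^{2m\tau/(p-1)}$ and $h\simeq r^{d_p}$.
\item[(b)] $f(s)=e^s$, with $U=a+2m\tau$ and $h\simeq r^d\log\frac er$.
\item[(c)] $F(s)=e^{|s|^q}$ for large $|s|$, where $0<q\le2$, with $U=(a+2m\tau)^{1/q}$ and $h\simeq r^d(\log\frac er)^{2/q-1}$.
\item[(d)] $F$ is even and $C^2$, and for large $s$ the ratio $\vartheta=sf/F$ exceeds $\frac{2n}{n-2m}$ and is nondecreasing, while $(\vartheta-2)/s^2$ is nonincreasing. Here $U$ is defined by $F(U)=aU^2e^{2m\tau}$, so that $k=2m/(\vartheta-2)$. This covers $F=\exp((\log|s|)^b)$ with $b>1$.
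\end{itemize}

\begin{theorem}\label{T2}
Let $m\ge1$, $n>2m$, and let $f$ be admissible with gauge $h$. Then every stationary solution of \eqref{eq} satisfies
\[
\Hm^h(\Sing u)=0 .
\]
In particular, $\Hm^{n-2m}(\Sing u)=0$.
\end{theorem}

\begin{remark}
The growth $e^{s^2}$ in (c) is that of the Adams inequality \cite{Ad} in $\R^{2m}$, and it is the threshold in all higher dimensions too. For every $q>2$ we give in Section \ref{examples} a nonlinearity with $\log f(s)\sim2ms^q$ and a stationary solution that is singular on an $(n-2m)$-plane. This $f$ meets all requirements of Definition \ref{adm}, except that $(1/k)'=q$.
\end{remark}

\begin{remark}
Theorem \ref{T2} is new already for $m=1$. It requires no scaling symmetry, and for $e^u$ it improves the measure estimate of \cite{FWWW} by a logarithm.
\end{remark}

Our last result concerns sequences of solutions. For $m=1$, compare part (1) with \cite{WW}.

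\begin{theorem}\label{T3}
Let $f$ be as in {\rm(a)} or {\rm(b)}. Let $u_i$ be stationary solutions with $u_i\rightharpoonup u$ in $W^{m,2}(\Omega)$ and
\[
|\nabla^mu_i|^2dy\rightharpoonup|\nabla^mu|^2dy+\nu\quad\hbox{as Radon measures in }\Omega .
\]
\begin{itemize}
\item[(1)] Let $f(s)=|s|^{p-1}s$. If $d_p$ is not an integer, then $\nu=0$. If $d_p$ is an integer, then $\nu$ is a $d_p$-rectifiable measure.
\item[(2)] Let $f(s)=e^s$. Then $\nu=0$.
\end{itemize}
When $\nu=0$, the convergence is strong in $W^{m,2}_{loc}$ and $u$ is a stationary solution.
\end{theorem}

We do not determine whether, for noninteger $d_p$, the dimension bound in Theorem \ref{T1} can always be lowered to the integer part of $d_p$. The usual dimension reduction needs homogeneous tangent solutions at all singular points, and our method does not provide them.

The three theorems rest on the two results of the next section.

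\section{A monotonicity formula with remainder}

Write $u_{x,r}$ for the mean of $u$ over $B_r(x)$, and set
\begin{align*}
L(x,r)&:=\sum_{j=0}^{m-1}r^{2j-n}\int_{B_r(x)}|\nabla^j(u-u_{x,r})|^2,\\
\Theta(x,r)&:=L(x,r)+r^{-d}\int_{B_r(x)}|\nabla^mu|^2 .
\end{align*}
Either quantity increases by at most a constant factor when a ball is replaced by a sub-ball of comparable radius.

Fix a smooth nonincreasing function $\gamma$ with $\gamma=1$ on $[0,1]$ and $\gamma=0$ on $[2,\infty)$. For a centre $x$, put $\gamma_r(y):=r^{-d}\gamma(|y-x|/r)$ and
\[
E(x,r):=\int\gamma_r\Big(\frac12|\nabla^mu|^2-F(u)\Big),\qquad
\bar u(x,r):=\frac{\int\gamma_ru}{\int\gamma_r}.
\]
Since $\partial_r(\gamma_r/\int\gamma_r)$ has mean zero,
\begin{equation}\label{mean}
|\bar u(x,r)-u_{x,2r}|+r|\partial_r\bar u(x,r)|\le CL(x,2r)^{1/2}.
\end{equation}
From now on $f$ is admissible. Unless stated otherwise, constants depend only on $m,n,\gamma,F,U,A$.

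\begin{theorem}\label{mono}
Let $u$ be a stationary solution and $B_{2r}(x)\Subset\Omega$. Then
\begin{equation}\label{M}
r\partial_rE(x,r)=m\int|y-x||\nabla\gamma_r|\,|\partial_{\rm rad}\nabla^{m-1}u|^2-2m\int\gamma_rF(u)+\mathcal R,
\end{equation}
where $\partial_{\rm rad}=\frac{y-x}{|y-x|}\cdot\nabla$ and $|\mathcal R|\le CL(x,2r)$. Also, for every $c\in\R$,
\begin{equation}\label{test}
\Big|\int\gamma_r(u-c)f(u)-\int\gamma_r|\nabla^mu|^2\Big|\le CL(x,2r)+C|\bar u(x,r)-c|\,L(x,2r)^{1/2}.
\end{equation}
\end{theorem}

\begin{remark}\label{sign}
In \cite{DDWW,Bl,LWZ1} the lower order terms are rearranged into total derivatives and squares. This is not always possible. For $m=3$, $p=\infty$ and radial $u\in C_c^\infty(\R^n\setminus\{0\})$, the form that would have to be nonnegative is $\int|y|^{6-n}(y\cdot\nabla u)\Delta^3u$. As a form in $y\cdot\nabla u$, in the variable $\log|y|$, it has the symbol
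\[
(n-6)\big[3\xi^4-(n^2-24n+68)\xi^2+8(n-2)(n-4)\big],
\]
which takes negative values as soon as $n\ge31$.
\end{remark}

We therefore leave $\mathcal R$ as it is. What we use is that $L$ contains no derivative of order $m$. This makes it summable over all scales, on average with respect to an arbitrary measure.

\begin{theorem}\label{trace}
Let $u\in W^{m,2}(B_{4R})$, and let $\nu$ be a finite Borel measure on $B_R$. Let $\Lambda:B_R\times(0,R]\to(0,\infty]$ be Borel and nonincreasing in $r$, with $\nu(B_r(x))\le r^d\Lambda(x,r)$. Then the measures $\nu_r:=\nu/\Lambda(\cdot,r)$ satisfy
\begin{equation}\label{growth}
\nu_r(B_\rho(z))\le C\rho^d\qquad(z\in\R^n,\ r\le\rho\le2R),
\end{equation}
and
\begin{equation}\label{tr}
\int_{B_R}\int_0^R\frac{L(x,2r)}{\Lambda(x,r)}\,\frac{dr}r\,d\nu(x)\le CR^d\,\Theta(0,4R).
\end{equation}
\end{theorem}

Inequality \eqref{tr} is a trace version of square function estimates such as that of Dorronsoro \cite{Do}. The freedom to let $\Lambda$ depend on $x$ and $r$ is essential.

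The plan is as follows. By Theorem \ref{mono}, the normalized energy density at $(x,r)$ is bounded by a quantity $S(x,r)$, the sum of the initial energy $\e$ and the remainder accumulated down to the scale $r$. We apply Theorem \ref{trace} with $\nu$ an energy measure and $\Lambda$ proportional to $S$. The inner integral then becomes $\log(S/\e)$. Hence the points where the density ever exceeds a multiple of $\sqrt\e$ carry only a fraction $C/|\log\e|$ of the energy. At all other points the nonlinear term is negligible, by a pointwise estimate of Hedberg's type \cite{He}. These two facts suffice for a blow-up argument.

\section{Proofs of Theorems \ref{mono} and \ref{trace}}

\subsection{The proof of Theorem \ref{mono}}

By scaling we take $x=0$ and $r=1$; the constants will not depend on $f$. We first observe that if $a$ is smooth and supported in $\overline B_2$, and $|\alpha|,|\beta|\le m$ with $|\alpha|+|\beta|\le2m-1$, then
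\begin{equation}\label{parity}
\Big|\int a\,\partial^\alpha v\,\partial^\beta v\Big|\le C_a\|v\|^2_{W^{m-1,2}(B_2)}\qquad(v\in W^{m,2}(B_2)).
\end{equation}
It suffices to consider smooth $v$. A term of total order at most $2m-2$ can be integrated by parts until both factors have order at most $m-1$. If the total order is $2m-1$, we exchange $\alpha$ and $\beta$ by $2m-1$ integrations by parts. This shows that the integral equals its own negative, plus terms of total order at most $2m-2$. So \eqref{parity} holds.

After a change of variables, stationarity reads
\begin{equation}\label{stat}
\mathcal T(X):=\int\nabla^mu\cdot[\nabla^m,X\cdot\nabla]u-\Big(\frac12|\nabla^mu|^2-F(u)\Big)\operatorname{div}X=0 .
\end{equation}
By the Leibniz rule, the first integrand equals $m\sum_{i,j}\partial_iX^j\,\nabla^{m-1}\partial_iu\cdot\nabla^{m-1}\partial_ju$ plus contractions of $\nabla^lX\otimes\nabla^mu\otimes\nabla^{m+1-l}u$ with $2\le l\le m$.

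Take $X=\gamma_r\,y$. By \eqref{parity} with $v=u-u_{0,2}$, the terms with $l\ge2$ contribute $O(L(0,2))$. Moreover,
\[
\partial_iX^j=\gamma_r\delta_{ij}-|\nabla\gamma_r|\frac{y_iy_j}{|y|},\qquad
\operatorname{div}X=2m\gamma_r-r\partial_r\gamma_r .
\]
Substituting these in \eqref{stat} gives \eqref{M}.

For \eqref{test} we use the following theorem of Brezis and Browder \cite{BB}. If $T\in W^{-m,2}(\R^n)\cap L^1_{loc}$, $v\in W^{m,2}(\R^n)$, and $Tv$ is bounded below by an integrable function, then $Tv\in L^1$ and $\langle T,v\rangle=\int Tv$.

By \eqref{F}, $sf(s)$ is bounded below. So, after localizing, $uf(u)\in L^1_{loc}$, and \eqref{eq} may be tested with $\zeta(u-c)$ for any $0\le\zeta\in C_c^\infty(\Omega)$. With $v=u-u_{0,2}$ we obtain
\[
\int\gamma_1(u-c)f(u)=\int\nabla^mv\cdot\nabla^m(\gamma_1v)+(u_{0,2}-c)\int v\,(-\Delta)^m\gamma_1 .
\]
Now \eqref{test} follows from \eqref{parity} and \eqref{mean}. \hfill$\Box$

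\subsection{The proof of Theorem \ref{trace}}

Let $r\le\rho\le R$, and let $Z\subset B_R$ be a Borel set of diameter less than $\rho$. For $x\in Z$ we have $\nu(Z)\le\nu(B_\rho(x))\le\rho^d\Lambda(x,r)$. Hence $\nu_r(Z)\le\rho^d$, and \eqref{growth} follows by covering.

For \eqref{tr}, scale to $R=1$. Subtract the mean of $u$ and extend it to $\R^n$ with $\|u\|^2_{W^{m,2}}\le C\Theta(0,4)$. Let $u=\sum_{i\ge0}u_i$ be an inhomogeneous Littlewood--Paley decomposition, and put $a_i:=2^{mi}\|u_i\|_2$. Then $\sum a_i^2\le C\Theta(0,4)$. Writing $L[u_i]$ for the quantity $L$ formed with $u_i$, set
\[
Y_{ij}^2:=\int L[u_i](x,2^{1-j})\,d\nu_{2^{-j}}(x),\qquad i,j\ge0 .
\]
Since $L^{1/2}$ is a seminorm and $\nu_r\le\nu_{2^{-j}}$ for $r\le2^{-j}$, the left side of \eqref{tr} is at most $C\sum_j(\sum_iY_{ij})^2$.

If $i\ge j$, Fubini's theorem, \eqref{growth} and Bernstein's inequality give
\[
Y_{ij}^2\le C\sum_{l=0}^{m-1}2^{2(m-l)j}\|\nabla^lu_i\|_2^2\le C2^{-2(i-j)}a_i^2 .
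\]
If $i<j$, we use
\[
L[u_i](x,2^{1-j})\le C\sum_{l=1}^m2^{-2lj}\sup_{B_{2^{-i}}(x)}|\nabla^lu_i|^2 .
\]
Divide $\R^n$ into cubes $D$ of side $2^{-i}$. By \eqref{growth}, $\nu_{2^{-j}}(D)\le C2^{-id}$. As $u_i$ is reproduced by convolution with a Schwartz kernel at scale $2^{-i}$, we have $\sum_D\sup_{3D}|\nabla^lu_i|^2\le C2^{in+2li}\|u_i\|_2^2$. Therefore $Y_{ij}^2\le C2^{-2(j-i)}a_i^2$.

In both cases $Y_{ij}\le C2^{-|i-j|}a_i$. Young's inequality for sequences completes the proof. \hfill$\Box$

\section{Energy estimates}

Put $w:=UU'=kU^2$ and $\kappa:=w'/(2w)$. By \eqref{U},
\begin{equation}\label{kappa}
\kappa=k\big(1-\tfrac12(1/k)'\big)\in[0,k].
\end{equation}
A subscript $r$ denotes the value at $\tau=\log\frac1r$. Thus $h(r)=r^dw_r$. As $r$ decreases, $w_r$ does not decrease, $k_r$ does not increase, and $U_r\to\infty$. Let
\[
M(K):=A+\max_{|s|\le K}\big(K|f(s)|+F(s)\big),\qquad\beta:=m/k(0).
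\]
The next lemma collects what we need about $f$. Its proof is elementary and is postponed to the appendix.

\begin{lemma}\label{alg}
{\rm(1)} If $U(0)\le K\le U_r/e$, then
\begin{equation}\label{gap}
r^{2m}M(K)\le Ck_r^2K^2(K/U_r)^\beta .
\end{equation}
{\rm(2)} There are $K_*\ge U(0)$ and $a_*<\frac12$ with the following property. Suppose that
\begin{equation}\label{H1}
R\le1,\qquad\max\{K_*,n|c|\}\le K\le U_R,
\end{equation}
and put
\[
\varphi(s):=(sf(s)+A)1_{\{|s|>K\}},\qquad J_r(s):=M(K)+r^{-2m}k_r^2(s-c)^2 .
\]
Then for $0<r\le R$ there are numbers $0\le a_r\le\min\{a_*,Ck_r\}$ and a bounded Borel function $\chi_r(s)\ge0$ such that, for all $s\in\R$,
\begin{gather}
0\le\varphi(s)\le\tfrac n{n-1}(s-c)f(s)+CM(K),\label{A1}\\
F(s)\le a_r(s-c)f(s)+CJ_r(s),\label{A2}\\
(2m+2\kappa_r)F(s)\le\kappa_r(s-c)f(s)+\chi_r(s)\varphi(s)+CJ_r(s),\label{A3}\\
\int_0^R\chi_r(s)\,\frac{dr}r\le C.\label{A4}
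\end{gather}
\end{lemma}

In the rest of this section $u$ is a stationary solution, $B_{4R}\Subset\Omega$, \eqref{H1} holds, and $Q$ is a number with
\begin{equation}\label{H2}
\Theta(0,4R)+|u_{0,4R}-c|^2\le Q,\qquad R^{2m}M(K)\le Q .
\end{equation}
We write
\[
\e:=Q/w_R,\qquad v:=u-c,\qquad d\mu:=\varphi(u)\,dy .
\]
Testing the equation with $v$ times a cutoff function and using \eqref{A1}, we get
\begin{equation}\label{mass}
\mu(B_{3R})\le CR^dQ .
\end{equation}
For $x\in B_R$ and $0<r\le R$ define
\[
b(x,r):=\bar u(x,r)-c,\qquad P(x,r):=\int\gamma_r\,\chi_r(u)\,d\mu,
\]
and, allowing also $r=0$,
\[
S(x,r):=\e+\int_r^R\frac{L(x,2\rho)+P(x,\rho)}{w_\rho}\,\frac{d\rho}\rho .
\]
Note that $Q\le w_rS(x,r)$.

\subsection{The density and the accumulated remainder}

No smallness is assumed in this subsection.

\begin{lemma}\label{dens}
For $x\in B_R$ and $0<r\le R$,
\begin{gather}
b(x,r)^2\le CS(x,r)\min\{U_r^2,\ w_r\log(eR/r)\},\label{b}\\
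\Theta(x,2r)\le Cw_rS(x,r).\label{theta}
\end{gather}
\end{lemma}

\begin{proof}
Fix $x$ and abbreviate $L=L(x,2r)$. A dot denotes $-r\partial_r$. By \eqref{mean}, $\dot b^2\le CL$, and by \eqref{H2}, $b(x,R)^2\le CQ$. The bound by $w_r\log(eR/r)$ in \eqref{b} follows from the Cauchy--Schwarz inequality. Since $\dot U=kU$ and $w=kU^2$, we also have
\begin{equation}\label{hardy}
\Big(\frac{b^2}{U^2}\Big)^{\!\cdot}+\frac{k^2b^2}{w}\le\frac{\dot b^2}{w}\le\frac{CL}{w}.
\end{equation}
Integration gives
\begin{equation}\label{hardy2}
\frac{b(x,r)^2}{U_r^2}+\int_r^R\frac{k_\rho^2\,b(x,\rho)^2}{w_\rho}\,\frac{d\rho}\rho\le CS(x,r).
\end{equation}
This completes the proof of \eqref{b}. In particular, $k_r^2b^2\le Cw_rS$.

Set $G:=L+k_r^2b^2+r^{2m}M(K)$, so that $\int\gamma_rJ_r(u)\le CG$. We use in turn \eqref{M}, \eqref{test} together with $\kappa\le k$, and \eqref{A3}:
\begin{align*}
w\,(E/w)^{\cdot}=\dot E-2\kappa E
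&\le\int\gamma_r\big((2m+2\kappa)F(u)-\kappa|\nabla^mu|^2\big)+CL\\
&\le\int\gamma_r\big((2m+2\kappa)F(u)-\kappa vf(u)\big)+CG\le P+CG .
\end{align*}
As $F\ge0$, we have $E(x,R)\le CQ$. Integrating and using \eqref{hardy2} and \eqref{H2}, we find
\[
E(x,r)\le Cw_rS(x,r).
\]
On the other hand, \eqref{A2} and \eqref{test} give
\[
E(x,r)\ge\Big(\frac12-a_*\Big)\int\gamma_r|\nabla^mu|^2-CG .
\]
If $r\le R/2$, then $L\le C\int_r^{2r}L(x,2\rho)\,d\rho/\rho$. Otherwise $L\le CQ$. Hence $G\le Cw_rS(x,r)$, and so $\Theta(x,r)\le Cw_rS(x,r)$. Applying this at the radius $2r$ proves \eqref{theta} for $r\le R/2$. For $r>R/2$ it follows from \eqref{H2}.
\end{proof}

The next lemma is the central estimate.

\begin{lemma}\label{ent}
Let $\e<\lambda\le\infty$. Let $\nu$ be a finite Borel measure on $B_R$ such that $\nu(B_r(x))\le C_1h(r)S(x,r)$ whenever $x\in B_R$, $0<r\le R$ and $S(x,r)\le\lambda$. Then
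\[
\int_{B_R}\log\frac{\min\{S(x,0),\lambda\}}{\e}\,d\nu(x)\le CC_1R^dQ .
\]
\end{lemma}

\begin{proof}
Apply Theorem \ref{trace} with $\Lambda=C_1w_rS(x,r)$ where $S(x,r)\le\lambda$, and $\Lambda=\infty$ elsewhere. By Fubini's theorem, \eqref{growth}, \eqref{A4} and \eqref{mass},
\[
\int_0^R\!\!\int P(x,r)\,d\nu_r(x)\,\frac{dr}r\le C\int_{B_{3R}}\int_0^R\chi_r(u(y))\,\frac{dr}r\,d\mu(y)\le CR^dQ .
\]
We add \eqref{tr} to this. It remains to note that, by the definition of $S$,
\[
\int_0^R\frac{L(x,2r)+P(x,r)}{\Lambda(x,r)}\,\frac{dr}r=\frac1{C_1}\log\frac{\min\{S(x,0),\lambda\}}\e .\qedhere
\]
\end{proof}

\subsection{The nonlinear term at small energy}

\begin{lemma}\label{small}
If $Q\le K^2$ and $\e$ is sufficiently small, then
\[
\mu(B_R)\le\frac{CR^dQ}{|\log\e|}.
\]
\end{lemma}

\begin{proof}
Let $\lambda:=\sqrt\e$.

\medskip\noindent{\bf Step 1.} \emph{The points where $S(x,0)>\lambda$.}
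Suppose $x\in B_R$ and $S(x,r)\le\lambda$, and write $b=b(x,r)$. By \eqref{b}, $6|b|\le U_r/e$ when $\e$ is small. We claim that, pointwise,
\begin{equation}\label{pt}
\varphi(u)\le2(v-b)f(u)+C\Big(1+\frac{|b|}K\Big)M(K)+Cr^{-2m}k_r^2b^2 .
\end{equation}
Where $|u|\le K$ this follows from the definition of $M$. Where $|u|>K$ and $|u|\ge6|b|$, we have $(v-b)/u\in[\frac12,\frac32]$ because $n\ge3$. Hence $2(v-b)f(u)\ge\varphi(u)-3A$. Where $K<|u|<6|b|$, both $\varphi(u)$ and $|(v-b)f(u)|$ are at most $CM(6|b|)$, and \eqref{gap} applies. This proves \eqref{pt}.

By \eqref{H2}, \eqref{b} and $Q\le K^2$,
\[
r^{2m}M(K)\frac{|b|}K\le\Big(\frac rR\Big)^{2m}Q^{1/2}|b|\le Cw_rS(x,r).
\]
Integrate \eqref{pt} against $\gamma_r$, and use \eqref{test} with $c+b$ in place of $c$. Together with Lemma \ref{dens}, this gives $\mu(B_r(x))\le Ch(r)S(x,r)$. So Lemma \ref{ent} applies to the restriction of $\mu$ to $B_R$, and
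\begin{equation}\label{bad}
\mu\big(\{x\in B_R:S(x,0)>\lambda\}\big)\le CR^dQ/|\log\e| .
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{The points where $S(x,0)\le\lambda$.}
Let $g(x):=\sup_{r\le R}\fint_{B_r(x)}|\nabla^mu|$. For almost every such $x$ and all $r\le R$, Sobolev's integral representation and Lemma \ref{dens} give
\[
|v(x)|\le C\fint_{B_r(x)}|v|+C\int_{B_r(x)}\frac{|\nabla^mu(y)|}{|x-y|^{n-m}}\,dy\le C_2\sqrt\lambda\,U_r+Cr^mg(x).
\]
We may assume $|u(x)|>K$, so that $|v(x)|\ge\frac23|u(x)|$. Put $N:=1/(3C_2\sqrt\lambda)$, which exceeds $e$ when $\e$ is small.

If $N|u(x)|\ge U_R$, choose $r\le R$ with $U_r=N|u(x)|$. Then $|u(x)|\le Cr^mg(x)$, and \eqref{gap} yields
\[
\varphi(u(x))\le M(|u(x)|)\le CN^{-\beta}r^{-2m}u(x)^2\le CN^{-\beta}g(x)^2 .
\]
If $N|u(x)|<U_R$, then \eqref{gap} with $r=R$ yields $\varphi(u(x))\le CN^{-\beta}R^{-2m}v(x)^2$. By the maximal function theorem and \eqref{H2},
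\[
\mu\big(\{x\in B_R:S(x,0)\le\lambda\}\big)\le C\e^{\beta/4}R^dQ .
\]
With \eqref{bad}, this proves the lemma.
\end{proof}

\section{Blow-up analysis and the proofs of Theorems \ref{T1} and \ref{T2}}

\subsection{Decay and small energy regularity}

\begin{lemma}\label{decay}
There are $\theta\in(0,\frac18)$ and $\e_1>0$ with the following property. If \eqref{H1} and \eqref{H2} hold and $Q\le\e_1\min\{w_R,K^2\}$, then $\Theta(0,4\theta R)\le\theta Q$.
\end{lemma}

\begin{proof}
Fix $\theta$ and suppose that no $\e_1$ works. Then there are $u_i,R_i,c_i,K_i,Q_i$ that violate the conclusion, with $Q_i/w_{R_i}\to0$ and $Q_i/K_i^2\to0$. The functions
\[
v_i(y):=Q_i^{-1/2}\big(u_i(R_iy)-c_i\big)
\]
are bounded in $W^{m,2}(B_4)$ by a constant independent of $\theta$. They solve
\[
(-\Delta)^mv_i=g_i:=Q_i^{-1/2}R_i^{2m}f(u_i(R_i\,\cdot)).
\]
Along a subsequence, $v_i\to v_\infty$ weakly in $W^{m,2}$ and strongly in $W^{m-1,2}$.

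From the definitions of $\varphi$ and $M$,
\[
|f(s)|\le\frac{M(K)+\varphi(s)}K,\qquad(s-c)f(s)\le2\varphi(s)+|s-c|\frac{M(K)}K .
\]
So \eqref{H2}, \eqref{mass} and Lemma \ref{small} give
\[
\int_{B_1}|g_i|\le C\frac{Q_i^{1/2}}{K_i}\to0,\qquad
\int_{B_1}(v_ig_i)_+\le\frac C{|\log(Q_i/w_{R_i})|}+C\frac{Q_i^{1/2}}{K_i}\to0 .
\]
The first limit shows that $\Delta^mv_\infty=0$ in $B_1$. The second shows that, for $0\le\zeta\in C_c^\infty(B_1)$,
\[
\limsup_i\int\nabla^mv_i\cdot\nabla^m(\zeta v_i)\le0=\int\nabla^mv_\infty\cdot\nabla^m(\zeta v_\infty).
\]
The terms in which a derivative falls on $\zeta$ converge. Hence $v_i\to v_\infty$ strongly in $W^{m,2}_{loc}(B_1)$. By interior estimates, $\Theta[v_\infty](0,4\theta)\le C_0\theta^2$ with $C_0=C_0(m,n)$. But $\Theta[v_i](0,4\theta)>\theta$. This is a contradiction if $C_0\theta<1$.
\end{proof}

\begin{theorem}\label{epsreg}
There are $\e_0,r_0>0$ with the following property. Let $u$ be a stationary solution, $B_r(x)\Subset\Omega$ and $r\le r_0$. If
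\[
\Theta(x,r)\le\e_0w_r,\qquad|u_{x,r}|^2\le\e_0U_r^2,
\]
then $|u|\le U_r$ almost everywhere in $B_{r/2}(x)$.
\end{theorem}

\begin{proof}
Let $z\in B_{r/2}(x)$, $R=r/8$, $R_i=\theta^iR$ and $c_i=u_{z,4R_i}$. There is $C_3$ with $|c_{i+1}-c_i|\le C_3\Theta(z,4R_i)^{1/2}$. We take
\[
K=\delta U_R,\qquad Q=\e_2k_RK^2=\e_2\delta^2w_R,
\]
where $\delta\le1/e$, and choose the constants in the following order.

First choose $\e_2$ so that $Q\le\e_1\min\{w_R,K^2\}$ and $C_3\sum_{i\ge0}(\theta^iQ)^{1/2}\le K/(2n)$. Next choose $\delta$ so that the right side of \eqref{gap} at the radius $R$, namely $Ck_R^2K^2\delta^\beta$, is at most $Q$. We also require $\delta8^{k(0)}\le1$, which gives $K\le U_r$. Then choose $r_0$ so that $K\ge K_*$. Finally choose $\e_0$ so that $\Theta(z,4R)\le Q$ and $|c_0|\le K/(2n)$.

We claim that $\Theta(z,4R_i)\le\theta^iQ$ and $|c_i|\le K/n$ for all $i$. If this holds up to the index $i$, then Lemma \ref{decay} applies at $z$ with $R_i$, $c_i$, $K$ and $\theta^iQ$. Indeed, $U_{R_i}\ge U_R$, $w_{R_i}\ge w_R$ and $R_i^{2m}M(K)\le\theta^iQ$. This gives the first inequality for $i+1$, and the second follows from the choice of $\e_2$. Thus $|u(z)|\le K\le U_r$ at every Lebesgue point $z$.
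\end{proof}

\subsection{The proof of Theorem \ref{T2}}

By \eqref{U} and \eqref{kappa}, $h$ is increasing and doubling, $h(0+)=0$, and $h(r)\ge w(0)r^d$. So it suffices to prove the first assertion.

Suppose that a compact set $Z\subset\Sing u$ has $\Hm^h(Z)>0$. We may assume that $Z\subset B_R$, with $R\le1$ and $B_{4R}\Subset\Omega$. By Frostman's lemma \cite{AH}, there is a nonzero measure $\nu$ on $Z$ with $\nu(B_r(x))\le h(r)$ for all $x$ and $r\le1$. Theorem \ref{trace} with $\Lambda=w_r$ shows that
\begin{equation}\label{dini}
\int_0^R\frac{L(x,2r)}{w_r}\,\frac{dr}r<\infty
\end{equation}
for $\nu$-almost every $x$. At any point where \eqref{dini} holds,
\begin{equation}\label{dini2}
L(x,r)=o(w_r),\qquad|u_{x,r}|+|\bar u(x,r)|=o(U_r)\qquad\hbox{as }r\to0 .
\end{equation}
The first statement follows by comparing $L$ at neighbouring radii. For the second, integrate \eqref{mean} over $(r,r_1)$ and use $\int_r^1w_\rho\,d\rho/\rho\le U_r^2$. This gives
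\[
|\bar u(x,r)-\bar u(x,r_1)|^2\le CU_r^2\int_0^{r_1}\frac{L(x,2\rho)}{w_\rho}\,\frac{d\rho}\rho ,
\]
and we let $r\to0$ and then $r_1\to0$.

Since $|\nabla^mu|^2\in L^1_{loc}$ and $r^n=o(h(r))$, the usual Vitali covering argument gives $\int_{B_r(x)}|\nabla^mu|^2=o(h(r))$ outside an $\Hm^h$-null set. Such a set is $\nu$-null. So at $\nu$-almost every $x$, Theorem \ref{epsreg} applies for small $r$, and $x\notin\Sing u$. This is a contradiction. \hfill$\Box$

\subsection{The proof of Theorem \ref{T1}}

The last assertion is Theorem \ref{T2} in case (a). For the first, use the invariance $u\mapsto\rho^{2m/(p-1)}u(\rho\,\cdot)$ to assume $x=0$ and $r=2r_0$.

Let $r_0\le\rho<\rho'\le2r_0$, and test \eqref{LE} with $u$ times a cutoff function between $B_\rho$ and $B_{\rho'}$. Interpolating the intermediate derivatives, we get
\[
\int_{B_\rho}|\nabla^mu|^2\le\frac12\int_{B_{\rho'}}|\nabla^mu|^2+\int_{B_{2r_0}}\Big(|u|^{p+1}+\frac{Cu^2}{(\rho'-\rho)^{2m}}\Big).
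\]
The standard iteration lemma and H\"older's inequality give $\|u\|^2_{W^{m,2}(B_{r_0})}\le C\e_*^{2/(p+1)}$ for $\e_*\le1$. For small $\e_*$, Theorem \ref{epsreg} yields $|u|\le C$ in $B_{r_0/2}$. \hfill$\Box$

\section{Sequences of solutions and the proof of Theorem \ref{T3}}

Let $\omega:=|\nabla^mu|^2dy+\nu$. Quantities with an index $i$ refer to $u_i$, and those without an index refer to $u$.

Testing the equation shows that $u_if(u_i)$ is bounded in $L^1_{loc}$. Hence $f(u_i)$ is locally equi-integrable, $f(u_i)\to f(u)$ in $L^1_{loc}$, and $u$ solves \eqref{eq}.

If $\nu=0$, the convergence is strong in $W^{m,2}_{loc}$, and $F(u_i)\to F(u)$ in $L^1_{loc}$. The latter is clear for $e^s$. For the power, it follows by testing the equations with $\zeta u_i$ and $\zeta u$. So \eqref{stat} passes to the limit. It remains to prove (1) and (2).

\medskip\noindent{\bf Step 1.} \emph{Density bounds.}
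The assertions are local. We work in a ball $B_{4R}\Subset\Omega$ so small that \eqref{H1} holds with $c=0$ and $K=K_*$. Choose $Q$ so that \eqref{H2} holds for all $u_i$. For $0<s\le R$ put
\[
Z_i(x,s):=\sup_{s\le r\le R}\frac1{w_r}\int\gamma_r|\nabla^mu_i|^2+\int_s^R\frac{L_i(x,2r)}{w_r}\,\frac{dr}r .
\]
By Lemma \ref{dens}, $Z_i(x,s)\le CS_i(x,0)$, and Lemma \ref{ent} applies to $|\nabla^mu_i|^2dy$ with $\lambda=\infty$. Thus
\[
\sup_{i,s}\int_{B_R}\log\big(1+Z_i(x,s)\big)\,|\nabla^mu_i|^2\,dx<\infty .
\]
For fixed $s$, the functions $Z_i(\cdot,s)$ converge uniformly to the continuous function $Z(\cdot,s)$ defined in the same way from $\omega$ and $u$. Let $i\to\infty$ and then $s\to0$. We find that at $\omega$-almost every $x\in B_R$, \eqref{dini} holds and
\begin{equation}\label{up}
\limsup_{r\to0}\omega(B_r(x))/h(r)<\infty .
\end{equation}

Suppose that at such a point $\liminf_{r\to0}\omega(\overline B_r(x))/h(r)<\e_0/2$. By \eqref{dini2}, there is a small $r$ for which Theorem \ref{epsreg} applies to $u_i$ for all large $i$. Then the $u_i$ are uniformly bounded near $x$, and they converge strongly there by elliptic estimates. So $x\notin\operatorname{supp}\nu$. Consequently,
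\begin{equation}\label{low}
\liminf_{r\to0}\omega(B_r(x))/h(r)>0\qquad\hbox{for $\nu$-almost every }x\in B_R .
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{The exponential.}
Let $x$ satisfy \eqref{dini}, and put $t=\log\frac1r$. Then $w_r\simeq t$ for small $r$. From \eqref{dini}, \eqref{dini2} and the Cauchy--Schwarz inequality,
\[
L(x,2r)=o(t),\qquad\int_r^R\big(L(x,2\rho)+L(x,2\rho)^{1/2}\big)\frac{d\rho}\rho=o(t).
\]
Testing the equation with $\gamma_\rho$ gives $\int\gamma_\rho e^u\le CL(x,2\rho)^{1/2}$. Integrate \eqref{M} for $u_i$ over $(r,R)$, drop the nonnegative term, and let $i\to\infty$. The result is $\int\gamma_r\,d\omega=o(t)$, so that $\omega(B_r(x))=o(h(r))$. By \eqref{low}, $\nu(B_R)=0$.

\medskip\noindent{\bf Step 3.} \emph{The power.}
Now $k=\frac{2m}{p-1}$, $w_r=kr^{-2k}$ and $(2m+2k)F(s)=ksf(s)$. Let $x$ satisfy \eqref{dini} and \eqref{up}, and put
\[
N(r):=r^{2k}\big(L(x,2r)+\bar u(x,r)^2\big),\qquad\Phi(r):=r^{2k}\int\gamma_r\,d\omega .
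\]
By \eqref{dini}, \eqref{dini2} and \eqref{hardy}, we have $N(r)\to0$ and $\int_0^RN\,dr/r<\infty$. Theorem \ref{mono} with $c=0$ gives
\[
-r\partial_r(r^{2k}E_i)\le CN_i,\qquad
r^{2k}\Big|E_i-\Big(\frac12-\frac1{p+1}\Big)\int\gamma_r|\nabla^mu_i|^2\Big|\le CN_i .
\]
Integrating and letting $i\to\infty$, we obtain
\[
\Phi(s)\le\Phi(r)+CN(s)+CN(r)+C\int_s^rN(\rho)\frac{d\rho}\rho\qquad(0<s<r\le R).
\]
So $\Phi$ has a finite limit at $0$. This holds for every choice of $\gamma$, in particular for one that vanishes on $[1+\sigma,\infty)$ with $\sigma>0$ arbitrarily small. Therefore $\lim_{r\to0}r^{-d_p}\omega(B_r(x))$ exists and is finite.

By \eqref{low}, $\nu$ is singular with respect to Lebesgue measure. Hence $\nu(B_r(x))/\omega(B_r(x))\to1$ for $\nu$-almost every $x$. It follows that $\nu$ has a positive and finite $d_p$-dimensional density $\nu$-almost everywhere. If a nonzero Radon measure has this property, then $d_p$ is an integer by Marstrand's theorem \cite{Ma}, and the measure is $d_p$-rectifiable by Preiss's theorem \cite{Pr}. This last step is the one used in \cite{Li,WW}. \hfill$\Box$

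\section{Appendix: Proof of Lemma \ref{alg} and singular examples}

\subsection{The proof of Lemma \ref{alg}}

Throughout, $t=\log\frac1r$. By \eqref{U}, $1/k(T)\le C(1+T)$ for all $T\ge0$.

(1) Write $K=U(T)$ and $\sigma=t-T$. By \eqref{F}, $M(K)\le Ce^{2mT}K^2/k(T)$. Concavity of $\log U$ gives
\[
\sigma\ge\frac{\log(U_r/K)}{k(T)}\ge\frac1{k(T)},\qquad\hbox{and hence}\qquad\frac1{k_r}\le\frac1{k(T)}+2\sigma\le3\sigma .
\]
Therefore
\[
r^{2m}M(K)\le Ck_r^2K^2\sigma^3e^{-2m\sigma}\le Ck_r^2K^2e^{-m\sigma}\le Ck_r^2K^2(K/U_r)^\beta .
\]

(2) Take $K_*=U(4nA)$. By \eqref{F} and $F\ge0$, we have $\varphi\ge0$. For $|s|>K$,
\begin{equation}\label{shift}
(s-c)f(s)=\Big(1-\frac cs\Big)(\varphi(s)-A)\ge\Big(1-\frac{|c|}{|s|}\Big)\varphi(s)-2A .
\end{equation}
For $|s|\le K$ we have $F(s)+|(s-c)f(s)|\le CM(K)$. These two facts prove \eqref{A1}.

If $K<|s|\le U_r/e$, part (1) gives $F(s)+|(s-c)f(s)|\le CM(|s|)\le CJ_r(s)$. So for $|s|\le\max\{K,U_r/e\}$, inequalities \eqref{A2} and \eqref{A3} hold with $\chi_r(s)=0$ and any $a_r\in[0,1]$.

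Now let $|s|=U(T)>\max\{K,U_r/e\}$, and define $T'$ by $U(T')=eU(T)$. Then $t<T'$. As $w=kU^2$ is nondecreasing, $k\ge e^{-2}k(T)$ on $[T,T']$. Thus
\begin{equation}\label{act}
k(T)\le e^2k_r,\qquad T'-T\le e^2/k(T)\le C(1+T).
\end{equation}
Since $k<d/2$ and $T\ge4nA$, we get from \eqref{F} and \eqref{act} that
\[
F(s)\le\min\Big\{\frac12-\frac3{4n},\ Ck_r\Big\}\varphi(s).
\]
With \eqref{A1}, this proves \eqref{A2} with $a_*=\frac n{n-1}(\frac12-\frac3{4n})<\frac12$.

Next,
\[
(2m+2\kappa_r)\frac{k(T)}{2m+2k(T)}-\kappa_r=\frac{2m\,(k(T)-\kappa_r)}{2m+2k(T)} .
\]
So \eqref{F} and \eqref{shift} give \eqref{A3} with
\[
\chi_r(s):=(k(T)-\kappa_r)_++\frac{nA}{1+T}+\kappa_r\frac{|c|}{|s|}.
\]

To prove \eqref{A4} we integrate these three terms over $\log\frac1R\le t\le T'$. The second contributes at most $C$, by \eqref{act}. Since $\kappa\le k=(\log U)'$, the third contributes at most
\[
\frac{|c|}{|s|}\log_+\frac{e|s|}{U_R}\le\frac{e|c|}{U_R}\le e .
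\]
The first contributes at most $e^2$ on $[T,T']$. On $[0,T]$, put $y=1/k$. By \eqref{kappa},
\[
k(T)-\kappa(t)=\frac1{y(T)}-\frac{1-y'(t)/2}{y(t)} .
\]
Where $y(t)\ge y(T)/2$, this is at most $y'(t)/(2y(t))\le y'(t)/y(T)$. Where $y(t)<y(T)/2$, it can be positive only if $y'(t)>1$, and then it is at most $1/y(T)\le y'(t)/y(T)$. Hence $\int_0^T(k(T)-\kappa)_+\,dt\le1$, and \eqref{A4} follows. \hfill$\Box$

\subsection{Singular examples}\label{examples}

Write points of $\R^n$ as $(y,z)\in\R^{n-N}\times\R^N$, with $N\ge2m$. Let $u=u(|z|)$ be a smooth solution of \eqref{eq} for small $z\ne0$. Suppose that $u^2$, $f(u)$, $F(u)$ and $|z|^{2j-2m}|\nabla^ju|^2$, $1\le j\le m$, are locally integrable. We check that $u$ is then a stationary solution across $\{z=0\}$.

Let $\zeta_\delta=\gamma(|z|/\delta)$. For a test function $\phi$, the norm $\|\nabla^m(\zeta_\delta\phi)\|_2$ is bounded and the support shrinks to a null set as $\delta\to0$. So \eqref{eq} holds in distributions.

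In \eqref{stat} we have $\mathcal T(X)=\mathcal T(\zeta_\delta X)$. Split $X=X_0+X_1$, where $X_0=X(y,0)$. Since $|\nabla^l(\zeta_\delta X_1)|\le C\delta^{1-l}$, we get $\mathcal T(\zeta_\delta X_1)\to0$. In $\mathcal T(\zeta_\delta X_0)$, the terms containing a derivative of $X_0$ integrate to zero in $y$, and the others are odd in $z$. Thus $\mathcal T(X)=0$.

\medskip\noindent\emph{The Lane--Emden equation.}
Let $k=\frac{2m}{p-1}$ and $2m+2k<N\le n$. The criterion applies to
\[
u=c|z|^{-k},\qquad c^{p-1}=\prod_{j=0}^{m-1}(k+2j)(N-2-k-2j)>0 .
\]
Its singular set has dimension $n-N$, which can be any integer in $[0,d_p)$.

\medskip\noindent\emph{Growth beyond $e^{s^2}$.}
Let $q>2$, $N=2m$, $t=\log\frac1{|z|}$ and $u=t^{1/q}$. Then
\[
(-\Delta)^mu=e^{2mt}\prod_{j=0}^{m-1}(4j^2-\partial_t^2)\,t^{1/q}=c\,e^{2mt}\,t^{1/q-2}\big(1+O(t^{-2})\big),\qquad c>0 .
\]
For large $s$, define $f(s)$ as this expression at $t=s^q$. Extend $f$ to a smooth nonnegative function that vanishes for $s\le0$, and let $F(s)=\int_0^sf$. As $s\to\infty$,
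\[
f(s)\sim cs^{1-2q}e^{2ms^q},\qquad\frac{F(s)}{sf(s)}\sim\frac1{2mq\,s^q}.
\]
So \eqref{F} holds with $U=(a+\tau)^{1/q}$, for which $(1/k)'=q$. The functions $f(u)$, $F(u)$ and $|z|^{2j-2m}|\nabla^ju|^2$ are $O(|z|^{-2m}t^{2/q-2})$, which is locally integrable because $q>2$. Hence $u$ is a stationary solution near $\{z=0\}$, and its singular set is this $(n-2m)$-plane.

\end{document}
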